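# Beating Greedy for Online Matching with Patience and for Unit-Inventory Assortments

Claude

*Autonomous unpublished manuscript*

**Abstract.** Under adversarial arrivals, the best competitive ratio known for online stochastic matching with patience is the 1/2 of the greedy algorithm. The same is true of online assortment optimization with arbitrary inventories. We show that 1/2 is not optimal for either problem: one algorithm beats it by a very small absolute constant, for all probabilities, vertex weights, patience values and substitutable choice models. When individual probabilities are small, we obtain 0.596. The proofs use the LP-free certificate of Goyal, Iyengar and Udwani. The standard LP cannot be used instead, because we show that no assortment algorithm beats 1/2 against it.

## 1. Introduction

There are $n$ items, each of which can be sold once. Item $i$ has reward $r_i\ge0$. Customers $t=1,\dots,T$ are chosen by an oblivious adversary and revealed one at a time.

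**Matching with patience.** Customer $t$ reveals success probabilities $p_{it}$ and a limit on the number of probes. We probe distinct unsold items one by one. The outcomes are independent, and the first success is a sale. More generally, the allowed probe strings may be any family closed under deleting entries. The model goes back to Bansal et al. [2].

**Assortments.** Customer $t$ reveals a choice model $\phi_t$ and a downward-closed family of feasible assortments. We offer a feasible set of in-stock products, and the customer buys at most one. We make the usual substitution assumption: $\phi_t(A,i)\ge\phi_t(B,i)$ for $i\in A\subseteq B$. Inventories are arbitrary, and each unit counts as an item.

**Benchmarks.** OPT is the expected reward of the best policy that knows the instance but not the random outcomes. It serves customers one at a time, in any adaptive order. For patience, Borodin and MacRury [3] use a stronger benchmark $\mathrm{OPT}^+$, which may also interleave the probes of different customers.

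### Previous results

- **Patience.** Brubach, Grammel, Ma and Srinivasan [4] proved the ratio 1/2. The known bounds are 1/2 and $1-1/e$ [3, Table 1], the upper bound coming from [11].
- **Assortments.** The ratio 1/2 is due to Chan and Farias [5] and to Golrezaei, Nazerzadeh and Rusmevichientong [6]. The latter reach $1-1/e$ when all inventories are large.
- **Patience one.** This is the stochastic rewards problem of Mehta and Panigrahi [12]. Goyal and Udwani [8] obtained $0.596(1-O(\sqrt p))$ when all probabilities are at most $p$. Huang et al. [9] obtained 0.611 for unweighted vanishing probabilities, against a fixed-order benchmark. In November 2026, Udwani [13] beat 1/2 for arbitrary probabilities, with 0.531 (weighted) and 0.591 (unweighted).

The analyses of Ranking and Perturbed Greedy rely on the fact that adding an item never makes another item less available. This can fail when a customer is shown several items. To my knowledge, no ratio above 1/2 was known for general patience, even without weights, or for assortments with arbitrary inventories.

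### New results

**Theorem 1.** Matching with patience and assortment optimization both have randomized online algorithms with
$$\mathrm{ALG}\ge(\tfrac12+10^{-10})\,\mathrm{OPT}.$$
For patience there is also one with $\mathrm{ALG}\ge(\frac12+10^{-24})\,\mathrm{OPT}^+$.

**Theorem 2.** Let $\Gamma=\int_0^\infty \frac{e^{-z}}{1+z}\,dz=0.596\ldots$ Suppose every individual success or purchase probability is at most $p$. Then, for every $\delta>0$, both problems have an online algorithm with
$$\mathrm{ALG}\ge\big(\Gamma(1-\sqrt p-p/2)-2\delta\big)\,\mathrm{OPT}.$$
Patience, assortment size and a customer's total purchase probability are unrestricted.

**Theorem 3.** For unit-inventory assortments, no online algorithm has a ratio above 1/2 against the choice-based LP. This holds even with unit rewards, no assortment constraints and vanishing purchase probabilities.

The algorithms make polynomially many calls to a solver for the single-customer problem. For patience, that solver is a dynamic program [4]. Theorem 1 is qualitative: its gain is tiny and the constant in its running time is huge. It settles whether 1/2 can be beaten, but does not determine the optimal ratio. For patience one, the constant in [13] is better.

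### Method

The LP-free certificate [7] compares an algorithm, item by item, with the sample paths of the benchmark itself. We may therefore choose how the two runs are coupled.

We give each item a hidden rank, a version of the random thresholds of [8, 12], and let the two runs share ranks. An item of low rank is hard to sell in both runs. The benchmark therefore offers it more often, and the algorithm is more likely to have it in stock. This correlation is the gain over 1/2. There are two obstacles.

1. A customer buys at most one item, so the other items' ranks affect both runs and can cancel the correlation. We subtract from each price a term that depends on the item's *unconditional* availability. This earns a bonus proportional to the variance caused by the other ranks.
2. Sales that the benchmark makes almost deterministically give little correlation. They form a fractional matching, and we cover them by occasionally running vertex-weighted Ranking [1].

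## 2. A common model, and hidden ranks

Customer $t$ has a finite, nonempty set of *actions*. An action uses a set of items and may be played only if they are unsold. Its *sale vector* $x\ge0$ is supported on that set and has $|x|:=\sum_i x_i\le1$. Playing it sells $i$ with probability $x_i$ and nothing with probability $1-|x|$. We assume:

> **(Sub)** For every action, with vector $x$, and every item set $R$, there is an action using only items of $R$ whose vector $x'$ has $x'_i\ge x_i$ for all $i\in R$.

For patience, an action is a probe string. For assortments, it is an assortment together with a designated unit of each product. In both cases, deleting the items outside $R$ proves (Sub). All our guarantees against OPT hold in this general model.

We generate outcomes as follows. The *ranks* $U_i$ are independent and uniform on $(0,1)$. Each item has a *level* $q_i$, initially 1.

Given a vector $y$ on unsold items with $a=|y|\in(0,1]$, the **race for $y$** lowers the levels continuously:
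$$q_i(z)=q_i\,(1-az)^{y_i/a},\qquad 0\le z\le1 .$$
It stops when some level first meets its rank, and that item is sold. Otherwise it stops at $z=1$ without a sale. Levels keep their values at the stopping point. The race for $y=0$ does nothing. We ignore ties, which have probability zero.

**Lemma 1.** In any adaptive sequence of races, the following hold conditionally on the history.

(a) The ranks of unsold items are independent, with $U_i$ uniform on $(0,q_i)$.

(b) The race for $y$ sells $i$ with probability $y_i$. Given this sale, the stopping point is uniform on $[0,1]$.

(c) Given this sale, the mean of $U_i$ is at least $q_i/(1+y_i)$, where $q_i$ is the level before the race.

*Proof.* About a surviving item, a race reveals only that its rank is below its new level. This gives (a) by induction.

The race survives to $z$ with probability $\prod_i(1-az)^{y_i/a}=1-az$. The hazard rate of $i$ at $z$ is $y_i/(1-az)$. So a sale of $i$ at $z$ has density $y_i$, which gives (b).

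Finally, $1-az\ge(1-z)^a$, so a sale of $i$ at $z$ has $U_i\ge q_i(1-z)^{y_i}$. Integrating gives (c). ∎

## 3. The pricing algorithm and its certificate

Fix a nondecreasing function $w$ on $[0,1]$ with $qw'(q)\le\frac12$, and deterministic offsets $c_{it}$. The *price* of $i$ during customer $t$ is $w(q_i)-c_{it}$. We require $w(q)-c_{it}\in[0,1]$ for all $q$. Let $1/\delta\ge2$ be an integer, and put $N=\delta^{-2}$ and $M=(1-\delta)N$.

**Algorithm.** For customer $t$, set $G_1=1$. For rounds $k=1,\dots,M$:

1. Among actions on unsold items, choose one maximizing $\sum_i r_i\,(w(q_i)-c_{it})\,x_i$, with a fixed tie-breaking rule. Call its vector $x^k$ and its value $h_k$.
2. Run the race for $x^k/(NG_k)$. If it makes a sale, go to the next customer. Otherwise set $G_{k+1}=G_k-|x^k|/N$.

Since $G_k\ge\delta$, each race has total mass at most $\delta$. Round $k$ is reached with probability $G_k$. Hence $i$ is sold in round $k$ with probability $x^k_i/N$.

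**Implementation with one action per customer.** Compute $x^1,\dots,x^M$ along the path on which no sale occurs. Draw $k$ uniformly from $\{1,\dots,N\}$. Play the $k$th action if $k\le M$, and otherwise do nothing. After a sale, draw $z$ uniformly and set the levels to their values at point $z$ of round $k$. If there is no sale, use their values at the end of round $M$.

By Lemma 1(b), the sales and levels have the same joint law as above. We therefore analyze the version with ranks.

Let $X_{it}$ indicate that $i$ is unsold when $t$ arrives, and let $X_i=X_{i,T+1}$. Let $Q_i$ be the final level of $i$ in the run where $U_i$ is replaced by 0. It depends only on the other ranks. That run agrees with the real run until $i$ is sold. Hence the real level of $i$ is always at least $Q_i$, and
$$X_i=\mathbf 1[U_i<Q_i].$$

**Lemma 2 (certificate).** For each $t$, let $x_t$ be a random convex combination of sale vectors of customer $t$. It may depend arbitrarily on the ranks. Put
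$$\theta_i=\mathbb E\sum_t(X_{it}-X_{i,t+1})\big(1-w(U_i)+c_{it}\big),$$
$$\eta_i=\mathbb E\sum_t x_{it}X_{it}\big(w(Q_i)-c_{it}\big).$$
Then $\theta_i,\eta_i\ge0$ and
$$\sum_i r_i\theta_i+(1-\delta)\sum_i r_i\eta_i\le(1+\delta)\,\mathrm{ALG}.$$

*Proof.* Nonnegativity holds because prices lie in $[0,1]$.

Let $P_i$ be the price of $i$ at the start of the round in which it is sold, and 0 if it is never sold. A round lowers $\ln q_i$ by at most $-\ln(1-\delta)\le2\delta$. So a sale to $t$ has $P_i\le w(U_i)-c_{it}+\delta$. Therefore
$$\sum_i r_i\theta_i+\sum_i r_i\,\mathbb EP_i\le(1+\delta)\,\mathrm{ALG}.\tag{1}$$

Condition on the history before customer $t$. This fixes $h_1\ge\dots\ge h_M$, which are monotone because prices only fall during the rounds. The expected contribution of $t$ to $\sum_i r_iP_i$ is $\frac1N\sum_kh_k$.

Let $K$ be the last round run. For $k<M$ we have $\Pr(K\le k)\le k/N\le k/M$. Thus $K$ stochastically dominates a uniform round, and
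$$(1-\delta)\,\mathbb E h_K\le\frac{1-\delta}{M}\sum_kh_k=\frac1N\sum_kh_k .$$
By (Sub) and $q_i\ge Q_i$, on every sample path
$$h_K\ge\sum_i r_i\,x_{it}X_{it}\big(w(Q_i)-c_{it}\big).$$
Take expectations, sum over $t$, and use (1). ∎

## 4. Properties of the benchmark

In Sections 4 and 5, OPT denotes the value of whichever benchmark is being considered. It solves a finite decision problem, so we may take it to be deterministic. It is at least the value of any online algorithm.

The benchmark proceeds in *steps*. Step $s$ belongs to one customer and has a sale vector $y_s$. A step is a whole action, or a single probe for the interleaving benchmark. We realize each step by a race, using ranks $U^*$.

The *weight* $b_s$ is the product of $1-|y_{s'}|$ over the earlier steps $s'$ of the same customer. Without interleaving, $b_s=1$.

Let $f_{it}(\mathcal H)$ be the probability that the benchmark sells $i$ to $t$ after history $\mathcal H$. On histories of probability zero, let the benchmark stop. At a step $s$ of customer $t$, give each pair $(i,t)$ two credits:

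- a *direct credit* $b_sy_{is}$;
- if the step makes a sale, a *continuation credit* $b_s(1-|y_s|)f_{it}(\mathcal H^-)$, where $\mathcal H^-$ is the history in which the step made no sale.

Let $x^*_{it}$ be the total credit of $(i,t)$, and let $\Lambda_i=\sum_tx^*_{it}$.

Without interleaving, continuation credits vanish, and $x_t^*$ is simply the sale vector played for $t$. With interleaving, a continuation credit vanishes unless $i$ is still unsold after the step, because no edge is probed twice.

Fix $\alpha\in(0,1]$. Define the following probabilities for the benchmark:

- $o_i$: item $i$ is sold;
- $d_i$: it is sold at a step with $y_{is}>0.9$;
- $\ell_i$: it is sold at a step with $b_s<\alpha$.

Thus $\mathrm{OPT}=\sum_i r_io_i$. Without interleaving, $\ell_i=0$.

**Lemma 3.** Each $x^*_t$ is a convex combination of sale vectors of customer $t$. There are also deterministic such combinations $\tilde x_t$ with $\sum_t\tilde x_{it}\ge\ell_i/\alpha$ for all $i$.

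*Proof.* Only interleaving needs an argument. Fix the outcomes of all edges not incident to $t$. The policy then determines the string of probes that $t$ would receive if all of them failed. In the real run, $t$ follows this string until its first success.

Applied from $\mathcal H^-$, this shows that $(f_{it}(\mathcal H^-))_i$ is an average of sale vectors of strings that may be appended to the probes already made for $t$. The vector $x_t^*$ is the corresponding average for the concatenated strings. If $t$ makes no purchase, $x_t^*$ is the vector of its actual string.

Next apply the observation from the empty history, and delete from the string all probes of weight at least $\alpha$. What remains is an allowed suffix. The deletion multiplies its sale probabilities by at least $1/\alpha$. Averaging over the other edges gives $\tilde x_t$. ∎

**Lemma 4.** Fix $i$ and omit its index.

(a) $\mathbb E\Lambda=o$ and $\operatorname{Var}\Lambda\le o(3-o)$.

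(b) With the other ranks fixed, $\Lambda$ is nonincreasing in $U^*$.

(c) The quantity $S:=\mathbb E[\Lambda(1-2U^*)]$ satisfies
$$S+o(1-o)\ge\alpha\Big(\frac{o-d}{20}-\ell\Big).$$

*Proof.* (a) We claim that the expected future credit of $(i,t)$ after $\mathcal H$ is $b\,f_{it}(\mathcal H)$, where $b$ is the product of $1-|y|$ over the past steps of $t$.

Use backward induction. At a step of another customer, the claim follows by averaging over the outcome. At a step of $t$, whether or not it makes a sale, the expected credit from that step onward is
$$b\,y_i+b(1-|y|)f_{it}(\mathcal H^-)=b\,f_{it}(\mathcal H).$$
This proves the claim.

It follows that $\mathbb E\Lambda=o$. Also, the expected future credit of $i$ is always at most $\sum_tf_{it}\le1$. Let $\gamma_s\in[0,1]$ be its credit at step $s$. Then
$$\mathbb E\Lambda^2=\mathbb E\sum_s\gamma_s\Big(\gamma_s+2\sum_{s'>s}\gamma_{s'}\Big)\le3o .$$

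(b) Runs with ranks $u'<u$ agree until $i$ is sold in the run with rank $u$. In that step both runs give $i$ the same direct credit. The run with rank $u$ gives it no further credit.

(c) Let $v_s$ be the level of $i$ before step $s$. By Lemma 1(a), a direct credit contributes $\mathbb E[b_sy_{is}(1-v_s)]$ to $S$. A continuation credit is determined at a time when $i$ is unsold, so its contribution is nonnegative. Dropping the steps with $b_s<\alpha$ gives
$$S\ge\alpha\Big(o-\ell-\mathbb E\sum_sy_{is}v_s\Big).\tag{2}$$

For $y,v\in[0,1]$,
$$yv\le1.9\,\frac{yv}{1+y}+\frac y{20}\,\mathbf 1[y>0.9].$$
By Lemma 1(c),
$$\mathbb E\sum_s\frac{y_{is}v_s}{1+y_{is}}\le\mathbb E\big[U^*\mathbf 1[i\text{ sold}]\big]\le\int_{1-o}^1u\,du=o-\frac{o^2}2 .$$
Hence
$$o-\mathbb E\sum_sy_{is}v_s\ge\frac{o-d}{20}-0.95\,o(1-o).$$
Substituting this into (2) proves (c). ∎

By Lemma 3, we may use $x_t=x_t^*$ in Lemma 2, under any coupling of $U$ and $U^*$. Then $\eta_i\le o_i$. Since $\mathrm{ALG}\le\mathrm{OPT}$, we get
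$$\mathrm{ALG}\ge\sum_i r_i(\theta_i+\eta_i)-2\delta\,\mathrm{OPT}.\tag{3}$$

## 5. Proof of Theorem 1

### 5.1 A correlation inequality

**Lemma 5.** Let $U$ be uniform on $(0,1)$ and independent of $\omega$. Let $\Lambda(U,\omega)\ge0$ be bounded and nonincreasing in $U$, and let $Q=Q(\omega)\in[0,1]$. Put
$$X=\mathbf 1[U<Q],\quad \mu=\mathbb EQ,\quad V=\operatorname{Var}Q,\quad \nu=\min(\mu,1-\mu).$$
Then $S=\mathbb E[\Lambda(1-2U)]$ is nonnegative, and
$$\operatorname{Cov}(\Lambda,X)\ge S\nu-\sqrt{\tfrac43\,V\operatorname{Var}\Lambda}.$$

*Proof.* Given $\omega$, let $\bar\Lambda$ and $\sigma^2$ be the mean and variance of $\Lambda$, and let $\hat S=\int_0^1(1-2u)\Lambda\,du$. We claim that $\hat S\ge0$ and
$$\int_0^q(\Lambda-\bar\Lambda)\,du\ge\hat S\min(q,1-q).$$
Both claims are linear in $\Lambda$, so it suffices to check $\Lambda=\mathbf 1[u<v]$. In that case $\hat S=v(1-v)$. The left side is $q(1-v)$ if $q\le v$ and $v(1-q)$ otherwise, so the claims hold.

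Cauchy–Schwarz gives $\hat S\le\sigma/\sqrt3$. Also $\min(Q,1-Q)\ge\nu-|Q-\mu|$. Therefore
$$\begin{aligned}\operatorname{Cov}(\Lambda,X)&=\mathbb E\int_0^Q(\Lambda-\bar\Lambda)\,du+\operatorname{Cov}(\bar\Lambda,Q)\\&\ge S\nu-\sqrt V\Big(\sqrt{\mathbb E\sigma^2/3}+\sqrt{\operatorname{Var}\bar\Lambda}\Big).\end{aligned}$$
Apply Cauchy–Schwarz once more, using $\mathbb E\sigma^2+\operatorname{Var}\bar\Lambda=\operatorname{Var}\Lambda$. ∎

### 5.2 The first algorithm

Take $\alpha=1$ for the benchmark without interleaving, and $\alpha=10^{-7}$ for the one with it. Set
$$\rho=1.1\cdot10^{-5}\alpha,\qquad\varepsilon=4.2\cdot10^{-9}\alpha^2,\qquad\delta=10^{-12}\alpha^2,$$
$$w(q)=\frac12+\frac q5,\qquad \tau(m)=\varepsilon\Big(m^{31}-\frac{32}{(1+32m)^2}\Big),\qquad\psi(m)=\frac m5-\tau(m).$$
On $[0,1]$ we have $|\tau|\le32\varepsilon<0.01$ and $0\le\tau'\le2079\varepsilon<\frac15$. Thus $0\le\psi'\le\frac15$, and $w(q)-\psi(m)\in[0.29,0.71]$.

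Algorithm $\mathrm{ALG}_1$ is the pricing algorithm with offsets $c_{it}=\psi(m_{it})$, where $m_{it}$ estimates $\mu_{it}=\mathbb EX_{it}$. To compute it, simulate $\lceil\delta^{-2}\ln(4nt^2/\delta)\rceil$ fresh runs on customers $1,\dots,t-1$, using the offsets already chosen. Let $m_{it}$ be the fraction of these runs in which $i$ is unsold.

By Hoeffding's inequality and a union bound, all estimates are within $\delta$ with probability at least $1-\delta$. Condition on simulations for which this holds. The offsets are now deterministic, and the ranks of the real run remain independent and uniform.

**The coupling.** With probability $\rho$, let $U^*=U$. Otherwise let $U^*$ be an independent vector of ranks.

Let $B_i$ be $\theta_i+\eta_i$ for the vectors $x_t^*$, with $c_{it}$ replaced by $\psi(\mu_{it})$ in the two formulas. Write $\mu_i=\mathbb EX_i$. The replacement changes $\theta_i+\eta_i$ by at most $\delta(1-\mu_i+o_i)$. So (3) gives
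$$\mathrm{ALG}_1\ge\sum_i r_iB_i-4\delta\,\mathrm{OPT}.\tag{4}$$

**Lemma 6.** For every item,
$$B_i\ge\Big(\frac12-\frac\varepsilon{16}-1.07\rho^2\Big)o_i+\varepsilon(o_i-d_i)-\frac{\rho\alpha}2\,\ell_i\mu_i .$$

*Proof.* Omit the index $i$. We have $\mu=\mathbb EQ$. Define $V$ and $\nu$ as in Lemma 5.

*Step 1: the term $\theta$.* Since $\psi$ is nondecreasing,
$$\sum_t(\mu_t-\mu_{t+1})\psi(\mu_t)\ge\int_\mu^1\psi=\frac{1-\mu^2}{10}-\int_\mu^1\tau.$$
Also,
$$\mathbb E\int_Q^1(1-w(u))\,du=\frac{1-\mu}2-\frac{1-\mu^2-V}{10}.$$
Adding these, the $\theta$ term of $B$ is at least $\theta_0+V/10$, where
$$\theta_0=\int_\mu^1\Big(\frac12-\tau\Big)\ge0.49(1-\mu).$$

*Step 2: the term $\eta$.* Put $\bar\pi=\frac12+\tau(\mu)$ and
$$\Pi=w(Q)-\psi(\mu)=\bar\pi+\frac{Q-\mu}5.$$
Since $\Pi\ge0.29$ and $\psi'\le0.2$,
$$X_t\big(w(Q)-\psi(\mu_t)\big)\ge X\Pi+0.29(X_t-X)-0.2(\mu_t-\mu).$$
Multiply by $x_t^*$ and take expectations. As $X_t\ge X$, the independent branch of the coupling alone gives
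$$\mathbb E[x_t^*(X_t-X)]\ge(1-\rho)\,\mathbb E[x^*_t]\,(\mu_t-\mu).$$
Because $0.29(1-\rho)\ge0.2$, the last two terms contribute a nonnegative amount.

From now on, evaluate $\Lambda$ at $U^*=U$. Since $\mathbb E[X\Pi]=\mathbb E[Q\Pi]=\mu\bar\pi+V/5$, the $\eta$ term is at least
$$(1-\rho)\,o\,\mathbb E[X\Pi]+\rho\,\mathbb E[\Lambda X\Pi]=o\Big(\mu\bar\pi+\frac V5\Big)+\rho\operatorname{Cov}(\Lambda,X\Pi).$$

Write $X\Pi=\bar\pi X+X(Q-\mu)/5$, where $0.49\le\bar\pi\le0.51$. Apply Lemmas 4(b) and 5 to the first part and Cauchy–Schwarz to the second. Using Lemma 4(a) and $0.51\sqrt{4/3}+0.2<0.8$, we get
$$\operatorname{Cov}(\Lambda,X\Pi)\ge0.49\,S\nu-0.8\sqrt{o(3-o)V}.$$

*Step 3: the variance bonus pays for the error.* Define $g$ by $\theta_0+\mu\bar\pi=\frac12+g$. Both $V$ and $\nu$ are at most $1-\mu$, so $\theta_0\ge0.4V+0.09\nu$. Split $\theta_0$ as $o\theta_0+(1-o)\theta_0$. Steps 1 and 2 then give
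$$\begin{aligned}B\ge{}& o\Big(\frac12+g\Big)+\Big[(0.5-0.2o)V-0.8\rho\sqrt{o(3-o)V}\Big]\\&+\nu\big[0.49\rho S+0.09(1-o)\big].\end{aligned}$$

Put $Y=\sqrt{(3-o)V}$. Since $0.5-0.2o\ge0.15(3-o)$, the first bracket is at least
$$0.15Y^2-0.8\rho\sqrt o\,Y\ge-1.07\rho^2o.$$
The second bracket is at least $0.49\rho\,(S+o(1-o))$. By Lemma 4(c) and $0.49\rho\alpha/20\ge64\varepsilon$, it is at least $64\varepsilon(o-d)-\rho\alpha\ell/2$. Using $\nu\le\mu$,
$$B\ge o\Big(\frac12+g-1.07\rho^2\Big)+64\varepsilon\nu(o-d)-\frac{\rho\alpha}2\ell\mu.\tag{5}$$

*Step 4: the function $\tau$ covers small $\nu$.* Direct integration gives
$$g=\mu\tau(\mu)-\int_\mu^1\tau=\varepsilon\Big[\mu^{32}+\frac1{(1+32\mu)^2}-\frac{1-\mu^{32}}{32}-\frac1{33}\Big].$$
By convexity, $\mu^{32}\ge1-32(1-\mu)$ and $(1+32\mu)^{-2}\ge1-64\mu$. Hence
$$g\ge\varepsilon(1-64\nu)^+-\varepsilon/16.$$
Finally, $o(1-64\nu)^++64\nu(o-d)\ge o-d$. Substituting into (5) proves the lemma. ∎

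We next bound the terms involving $\ell_i$. They vanish without interleaving. With interleaving, apply Lemma 2 to the vectors $\tilde x_t$ of Lemma 3. For these, $\eta_i\ge0.29\,\ell_i\mu_i/\alpha$, and so
$$\sum_i r_i\ell_i\mu_i\le4\alpha\,\mathrm{OPT}.$$
As $\alpha=10^{-7}$, these terms cost at most $2\rho\alpha^2\,\mathrm{OPT}=2.2\cdot10^{-12}\alpha^2\,\mathrm{OPT}$.

Now sum Lemma 6 in (4), and subtract another $\delta\,\mathrm{OPT}$ for inaccurate simulations. The losses $\varepsilon/16$, $1.07\rho^2$, $5\delta$ and the one just bounded total at most
$$(2.625+1.295+0.05+0.022)\cdot10^{-10}\alpha^2<4\cdot10^{-10}\alpha^2$$
times OPT. With $D=\sum_i r_id_i$, we obtain the unconditional bound
$$\mathrm{ALG}_1\ge\Big(\frac12+3.8\cdot10^{-9}\alpha^2\Big)\mathrm{OPT}-\varepsilon D.\tag{6}$$

### 5.3 The second algorithm, and the mixture

Join $i$ to $t$ if some action of $t$ using only $i$ sells it with probability above 0.9. This graph is revealed online.

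Aggarwal, Goel, Karande and Mehta [1] give a randomized online algorithm for bipartite matching with weights on the offline vertices. Its expected weight is at least $1-1/e$ times that of a maximum-weight matching. Algorithm $\mathrm{ALG}_2$ runs it on this graph and plays the action of each matched edge. Each item is tried at most once, so it is unsold when tried.

Let $d_{it}$ be the probability that the benchmark sells $i$ to $t$ at a step with $y_{is}>0.9$. By (Sub), these numbers are supported on the graph. They form a fractional matching of weight $D$. The bipartite matching polytope is integral, so
$$\mathrm{ALG}_2\ge0.9(1-1/e)D\ge D/1.76 .$$

At the start, choose $\mathrm{ALG}_2$ with probability $\zeta=1.76\varepsilon=7.392\cdot10^{-9}\alpha^2$, and otherwise choose $\mathrm{ALG}_1$. The contribution $\zeta\,\mathrm{ALG}_2\ge\varepsilon D$ covers the last term of (6). The expected reward is therefore at least
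$$(1-\zeta)\Big(\frac12+3.8\cdot10^{-9}\alpha^2\Big)\mathrm{OPT}\ge\Big(\frac12+10^{-10}\alpha^2\Big)\mathrm{OPT}.$$
The two values of $\alpha$ give Theorem 1. ∎

## 6. Proof of Theorem 2

Here the benchmark does not interleave. Decrease $\delta$ if necessary so that $1/\delta\ge2$ is an integer. Use zero offsets and the price function that gives the constant 0.596 for patience one in [8]:
$$w(e^{-L})=W(L):=\int_0^\infty\frac{e^{-z}}{1+L+z}\,dz,\qquad w(0)=0 .$$
Then $0\le W\le\Gamma$, and integration by parts gives $W'=W-\frac1{1+L}$. Also $0\le-W'(L)\le-W'(0)=1-\Gamma<\frac12$. So $w$ is admissible in Section 3.

Put $\Theta(u)=-\ln u$. For every $q\in(0,1]$,
$$\int_q^1(1-w)+w(q)\int_0^q\Theta=\Gamma .\tag{7}$$
Indeed, this holds at $q=1$. With $q=e^{-L}$, the derivative of the left side in $L$ is
$$e^{-L}\big[1-W+(1+L)W'-LW\big]=0.$$

Let $0\le f\le\Theta$. Since $w\le\Gamma$ and $\int_0^1\Theta=1$, equation (7) gives
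$$\int_q^1(1-w)+w(q)\int_0^qf\ge\Gamma-\Gamma\int_0^1(\Theta-f)=\Gamma\int_0^1f .$$
Take $U^*=U$, fix $i$, and condition on the other ranks. Apply the last inequality with $q=Q_i$ and $f=\min(\Lambda_i,\Theta)$. Averaging gives
$$\theta_i+\eta_i\ge\Gamma\Big(o_i-\mathbb E\big(\Lambda_i-\Theta(U_i)\big)^+\Big).\tag{8}$$

It remains to bound the last expectation. Omit the index $i$, and let $e^{-H}$ be the final level of the item in the benchmark's run.

A step with vector $y$ and $a=|y|>0$ adds $y_i$ to $\Lambda$ and $y_iZ$ to $H$. Here $Z=-\ln(1-az)/a$, evaluated at the stopping point. The variable $Z$ is exponential with rate $a$, capped at $-\ln(1-a)/a$. Integration gives
$$\mathbb EZ=1,\qquad\operatorname{Var}Z=2\sum_{k\ge3}\frac{a^{k-2}}{k(k-1)}\le1 .$$
So $\Delta=\Lambda-H$ is a sum of martingale differences, and
$$\mathbb E\Delta^2\le\mathbb E\sum_sy_{is}^2\le p\,o.$$

There are two cases.

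- If the benchmark sells $i$, then $\Theta(U)=H$. By Cauchy–Schwarz, this event contributes at most $\sqrt{o\cdot po}=o\sqrt p$ to $\mathbb E(\Lambda-\Theta(U))^+$.
- Otherwise, by Lemma 1(a), $\Theta(U)-H$ is exponential with mean 1 given the history. Its density is at most 1, so this event contributes at most $\mathbb E\Delta^2/2\le po/2$.

By (8), $\theta_i+\eta_i\ge\Gamma(1-\sqrt p-p/2)\,o_i$. Now apply (3). ∎

## 7. Proof of Theorem 3

With unit inventories, the choice-based LP of [6] maximizes $\sum_{i,t}r_ix_{it}$. Each $x_t$ must be a convex combination of sale vectors of customer $t$, and $\sum_tx_{it}\le1$ for every $i$. Our instance is triangular, in the style of [10, 11, 12].

There are $m$ groups of $m$ items, all with reward 1, and $m$ phases of $m$ customers. Initially every group is active. After each phase, a uniformly random active group becomes inactive.

If an assortment meets $j\ge1$ active groups, each offered item in an active group is bought with probability $1/(mj)$. Other items are never bought. These probabilities are at most $1/m$ and sum to at most 1. Enlarging the assortment cannot decrease $j$, so substitution holds.

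In phase $k$, the LP can offer the whole group that becomes inactive after that phase. Its value is therefore $m^2$.

Now fix an online algorithm. Give a group with $a$ unsold items the potential
$$\Phi=\sum_{l=a+1}^m\frac1l\ge\ln\frac{m+1}{a+1}.$$
Suppose an assortment meets $j$ active groups. Each of them gains potential at most $\frac a{mj}\cdot\frac1a$ in expectation. The total expected gain is thus at most $1/m$ per customer, and at most 1 per phase.

Consider the group that becomes inactive after phase $k<m$. Given the history through the customers of a phase $l\le k$, it is uniform among the $m-l+1$ active groups. So its final potential satisfies
$$\mathbb E\Phi\le\sum_{l=1}^k\frac1{m-l+1}\le\ln\frac m{m-k}.$$
Jensen's inequality gives $\mathbb E[a+1]\ge(m+1)(m-k)/m$. Its expected sales are therefore at most $(m+1)k/m$. This bound is trivial for $k=m$.

Summing over $k$, the algorithm earns at most $(m+1)^2/2$ on average over the instances. On some fixed instance, its ratio to the LP is at most $\frac12(1+1/m)^2$. Let $m\to\infty$. ∎
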